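\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{primedinner}{Theorem}
\newenvironment{primed}[1]{\renewcommand\theprimedinner{#1}\primedinner}{\endprimedinner}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}
\newcommand{\sU}{\mathsf U}
\newcommand{\sw}{\mathsf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
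\newcommand{\fd}{\mathfrak d}
\newcommand{\Oe}{O(e^{-\frac ch})}

\title{\Large Small eigenvalues of the Witten $p$-Laplacian: an Eyring--Kramers law for every exponent and in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an arbitrary Morse function on a closed Riemannian manifold and let $d_{f,h}=h\,e^{-f/h}\,d\,e^{f/h}$. We study, as $h\to0$, the nonlinear eigenvalue problem
$$d_{f,h}^*\big(|d_{f,h}\psi|^{p-2}d_{f,h}\psi\big)=\lambda\,|\psi|^{p-2}\psi$$
for differential forms of any degree. For every $1<p<\infty$, we prove an Eyring--Kramers formula, with its exact prefactor, for all the small min-max eigenvalues. We also locate all the other small eigenvalues, including those which are not variational. For generic $f$, the low-lying spectrum consists of one exponentially narrow cluster per bounded bar of the bar code of $f$, and each cluster has a complete asymptotic expansion. The formula for the min-max values extends to $p=1$ and $p=\infty$. It gives in particular the sharp low temperature behaviour of the $L^p$ Poincar\'e constants and of the Cheeger constant of a Gibbs measure.\\
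\textbf{Keywords:} Witten Laplacian, $p$-Laplacian, Eyring--Kramers formulas, Cheeger constant, Thom--Smale complex, bar codes.\\
\textbf{MSC 2020:} 35P30, 35P15, 58J50, 58E05, 81Q20.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting}

Throughout this work, $(M,g)$ is a closed, connected and oriented Riemannian manifold of dimension $n\geq1$, and $f:M\to\R$ is a $C^\infty$ Morse function. We write $\Omega^\ell$ for the space of smooth real $\ell$-forms, and $p'$ for the exponent conjugate to $p\in[1,\infty]$. For $h>0$, Witten's differential \cite{Wit} is
$$d_{f,h}:=h\,e^{-\frac fh}\,d\,e^{\frac fh}=h\,d+df\wedge\,,$$
and $d_{f,h}^*$ is its formal adjoint. A degree $k\in\{0,\dots,n-1\}$ is fixed once and for all.

\begin{definition}\label{de.eig}
Let $1<p<\infty$. A number $\lambda>0$ is an eigenvalue of the Witten $p$-Laplacian in degree $k$ if there is a $k$-form $\psi\in L^p\setminus\{0\}$ such that $d_{f,h}\psi\in L^p$ and, in the sense of distributions,
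\begin{equation}\label{eq.eig}
d_{f,h}^*\big(|d_{f,h}\psi|^{p-2}d_{f,h}\psi\big)=\lambda\,|\psi|^{p-2}\psi\,.
\end{equation}
We then call $\lambda^{1/p}$ a singular value. The set of singular values is denoted by $\mathcal S_{p,h}$.
\end{definition}

\noindent
For $p=2$, letting $k$ vary, one obtains the nonzero spectrum of the Witten Laplacian $\Delta_{f,h}=(d_{f,h}+d_{f,h}^*)^2$. For $k=0$ and $u=e^{f/h}\psi$, equation \eqref{eq.eig} is the eigenvalue problem for a weighted $p$-Laplacian:
$$-h^p\,e^{\frac{pf}h}\,{\rm div}\big(e^{-\frac{pf}h}\,|\nabla u|^{p-2}\nabla u\big)=\lambda\,|u|^{p-2}u\,.$$

\noindent
Eigenvalues are produced by a min-max procedure. Let us call \emph{admissible} a compact subset $\cA$ of a real normed space such that $\cA=-\cA$ and $0\notin\cA$. We use the $\mathbb Z_2$-cohomological index of Fadell and Rabinowitz. It has the following properties (see \cite{FR} and \cite[Chapter~2]{PAO}; the third one follows from continuity and subadditivity).
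\begin{itemize}
\item[(i1)] $\ind\cA\ge1$ if and only if $\cA\neq\emptyset$, and $\ind\mathbb S^{m-1}=m$.
\item[(i2)] If there is an odd continuous map $\cA\to\cA'$, then $\ind\cA\le\ind\cA'$.
\item[(i3)] If $\varphi:\cA\to\R^m$ is odd and continuous, then $\ind\varphi^{-1}(0)\geq\ind\cA-m$.
\item[(i4)] The join of $\cA$ with $\mathbb S^{m-1}$ has index $\ind\cA+m$.
\end{itemize}
Given two norms $\sA$ and $\sB$ on a real vector space, with $\sA$ continuous for $\sB$, we set
$$\mathsf s_j(\sB/\sA):=\inf\Big\{\max_{\cA}\,\frac{\sB}{\sA}\ ;\ \cA\text{ admissible for }\sB,\ \ind\cA\geq j\Big\}.$$

\begin{definition}\label{de.minmax}
Let $1\le p\le\infty$. On $\cE:=d_{f,h}\Omega^k$, consider the $L^p$ norm and the norm
$$\|\eta\|_{L^p,\flat}:=\inf\big\{\|\psi\|_{L^p}\ ;\ \psi\in\Omega^k,\ d_{f,h}\psi=\eta\big\}.$$
The min-max singular values are $s_{j,h}:=\mathsf s_j\big(\|\cdot\|_{L^p}/\|\cdot\|_{L^p,\flat}\big)$, for $j\geq1$.
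\end{definition}

\noindent
For $p=2$, these are the nonzero singular values of $d_{f,h}$ on $k$-forms, with multiplicity. For every $p$, the number $s_{1,h}$ is the best constant in the Poincar\'e inequality
\begin{equation}\label{eq.poinc}
s_{1,h}\,\inf_{\zeta\in\Omega^k\cap\ker d_{f,h}}\|\psi-\zeta\|_{L^p}\ \le\ \|d_{f,h}\psi\|_{L^p}\,,\qquad\psi\in\Omega^k .
\end{equation}

\subsection{The Eyring--Kramers law and the spectrum of the $p$-Laplacian}

For $p=2$ and $k=0$, the small eigenvalues of \eqref{eq.eig} are, up to a change of time unit, the relaxation rates of the overdamped Langevin dynamics in the potential $f$. They are exponentially small, with exponents given by energy barriers \cite{HS,HKS}. The Eyring--Kramers law is the finer statement
\begin{equation}\label{eq.EK}
\lambda_h=A\,h\,e^{-\frac{2E}h}\,\big(1+o(1)\big),
\end{equation}
where $A$ is computed from the Hessians of $f$ at a minimum and at a saddle point. For generic Morse functions, it was proved by Bovier, Eckhoff, Gayrard and Klein \cite{BEGK,BGK} using capacities, and by Helffer, Klein and Nier \cite{HKN}, who obtained a complete expansion. Michel \cite{Mic} removed the genericity assumption. Menz and Schlichting \cite{MS} treated the Poincar\'e and logarithmic Sobolev constants, and Le Peutrec and Nectoux \cite{LN} the Dirichlet problem with critical points on the boundary. We refer to \cite{Ber} for a survey.\medskip

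\noindent
In higher degree, and still for $p=2$, Helffer and Sj\"ostrand \cite{HS} and Bismut and Zhang \cite{BZ} compared the complex spanned by the low-lying eigenforms with the Thom--Smale complex. Le Peutrec, Nier and Viterbo \cite{LNV1} proved \eqref{eq.EK} in all degrees for generic Morse functions, the barriers $E$ being the lengths of the bars in the bar code of $f$. In \cite{LNV2}, they obtained the exponents for functions with finitely many critical values, and the prefactors in many further cases.\medskip

\noindent
Much less is known for $p\ne2$. In dimension one, Muckenhoupt's criterion \cite{Muc} gives the $L^p$ Poincar\'e constants up to bounded factors. On manifolds, there are geometric lower bounds on the first eigenvalue of related $p$-Laplacians on forms \cite{Set,MQY}, and a Cheeger-type constant for coexact $1$-forms is studied in \cite{BC}. These results do not concern the regime $h\to0$. Moreover, the structure of the spectrum of the $p$-Laplacian is an old problem, even without a weight \cite{Lin}. The min-max procedure may miss some eigenvalues. This happens on graphs \cite{Amg,Zha}, for periodic problems on the line \cite{BR} and, as Bobkov recently showed, on Euclidean domains \cite{Bob}.

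\subsection{Motivation and results}

{\bf Motivation.} The question addressed here is whether the Eyring--Kramers law has a counterpart for $p\neq2$. For $k=0$, this asks for the low temperature behaviour of the $L^p$ Poincar\'e constants of a Gibbs measure and, when $p=1$, of its isoperimetric constant. As far as we know, no sharp formula was available for any $p\ne2$ in dimension $n\geq2$, even for the first eigenvalue on functions. A full answer must also account for the eigenvalues which are not of min-max type, and estimates of Rayleigh quotients alone do not locate them.\medskip

\noindent
{\bf Results.} Let $\sU_\ell$ be the set of critical points of $f$ of index $\ell$ and let $m_\ell$ be its cardinality. We set
$$r:=\sum_{\ell=0}^k(-1)^{k-\ell}\big(m_\ell-\dim H^\ell(M,\R)\big),$$
so that $r=m_0-1$ when $k=0$. Our preliminary result counts the small min-max values, and shows that Witten's gap persists for the whole nonlinear spectrum.

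\begin{theorem}\label{th.count}
Let $1\le p\le\infty$. There is $c_0>0$ such that the following holds for every $h$ small enough.
\begin{enumerate}
\item One has $s_{j,h}\le e^{-c_0/h}$ for $j\le r$, and $s_{r+1,h}>c_0\sqrt h$.
\item If $1<p<\infty$, the set $\mathcal S_{p,h}$ contains every $s_{j,h}$ and does not meet $(e^{-c_0/h},c_0\sqrt h\,]$.
\end{enumerate}
\end{theorem}

\noindent
The bar code of $f$ with real coefficients has exactly $r$ bounded bars in degree $k$. We write them $[f(x_j),f(z_j))$, with $x_j\in\sU_k$ and $z_j\in\sU_{k+1}$, and we order their lengths $E_j=f(z_j)-f(x_j)$ so that $E_1\geq\dots\geq E_r>0$ (see Section~\ref{se.bar}). The bar $j$ is called \emph{simple} if
\begin{itemize}
\item[--] $E_i\neq E_j$ for every $i\ne j$, and
\item[--] $x_j$ and $z_j$ are the only critical points of their index on their respective level sets.
\end{itemize}
For a generic Morse function, all the bars are simple.

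For a critical point $z$, let $\Lambda_+(z)$ be the product of the positive eigenvalues of $\Hess f(z)$, and let $\Lambda_-(z)$ be the product of the absolute values of its negative eigenvalues. We define
\begin{equation}\label{eq.w}
\sw_p(z):=\Lambda_-(z)^{\frac1{2p'}}\,\Lambda_+(z)^{-\frac1{2p}}\qquad\text{and}\qquad\beta_p:=p^{\frac1p}\,(p')^{\frac1{p'}},
\end{equation}
with $\beta_1=\beta_\infty=1$. Finally, $\epsilon_p(h)$ stands for a quantity which is $O(h)$ if $1<p<\infty$, and $o(1)$ if $p\in\{1,\infty\}$.\medskip

\noindent
The main results are Theorems~\ref{th.minmax} and~\ref{th.all} in Section~\ref{se.main}. They apply to every Morse function, and they involve a finite dimensional problem introduced in Section~\ref{se.bar}. Here are shorter versions.

\begin{primed}{\ref{th.minmax}'}
Let $1\le p\le\infty$ and let $f$ be any Morse function. For every $j\in\{1,\dots,r\}$,
\begin{equation}\label{eq.main}
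s_{j,h}=\sigma_j\,\sqrt{\frac{\beta_p\,h}{2\pi}}\ e^{-\frac{E_j}h}\,\big(1+\epsilon_p(h)\big),
\end{equation}
where $\sigma_j>0$ is a min-max value of an explicit finite dimensional problem. If the bar $j$ is simple, then
\begin{equation}\label{eq.simple}
\sigma_j=|\kappa_j|\,\frac{\sw_p(z_j)}{\sw_p(x_j)}\,,
\end{equation}
where $\kappa_j$ is a nonzero rational number independent of $p$, equal to $\pm1$ when $k=0$.
\end{primed}

\begin{primed}{\ref{th.all}'}
Let $1<p<\infty$ and assume that all the bars are simple. Then the factor $1+\epsilon_p(h)$ in \eqref{eq.main} has a complete asymptotic expansion in powers of $h$. Moreover, there are $c_0,c>0$ such that, for $h$ small enough, every $s\in\mathcal S_{p,h}\cap(0,c_0\sqrt h\,]$ satisfies
$$s=s_{j,h}\,\big(1+\Oe\big)\quad\text{for some }j\in\{1,\dots,r\}.$$
\end{primed}

\noindent
Since $\beta_2=2$, the squares of \eqref{eq.main} and \eqref{eq.simple} give back the formula of \cite{LNV1} when $p=2$. The case $k=0$, $j=1$ reads as follows.

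\begin{corollary}\label{co.cheeger}
Let $1\le p<\infty$, let $\nu_T$ be the probability measure proportional to $e^{-f/T}d{\rm Vol}$, and set
$$\lambda_p(T):=\inf_{u\text{ nonconstant}}\ \frac{\int|\nabla u|^p\,d\nu_T}{\min_{t\in\R}\int|u-t|^p\,d\nu_T}\,.$$
Assume that $m_0\geq2$ and that the longest bounded bar $[f(x),f(z))$ in degree $0$ is simple. Let $\mu$ be the negative eigenvalue of $\Hess f(z)$. Then, as $T\to0$ and with $0^0=1$,
$$\lambda_p(T)=(p-1)^{-\frac{p-1}2}\Big(\frac{|\mu|}{2\pi T}\Big)^{\frac p2}\sqrt{\frac{\det\Hess f(x)}{|\det\Hess f(z)|}}\ e^{-\frac{f(z)-f(x)}T}\,\big(1+\epsilon_p(T)\big).$$
\end{corollary}

\noindent
By the coarea formula, $\lambda_1(T)$ is the Cheeger constant of $\nu_T$. Its product with the thermal velocity $\sqrt{T/2\pi}$ is thus equivalent to the rate of harmonic transition state theory \cite{Vin}, while $T\lambda_2(T)$ is equivalent to Kramers' rate. The two classical rates are the cases $p=1$ and $p=2$ of a single formula. As a second application, Corollary~\ref{co.network} gives a network approximation for the effective conductivity of high contrast power-law media.\medskip

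\noindent
Let us also say what is not proved. We do not claim that the clusters of Theorem~\ref{th.all}' are single points. When several bars have the same length, we show that the rescaled singular values can only accumulate at critical values of the finite dimensional problem, and that its min-max values are reached. We do not show that all its critical values are reached.

\subsection{Strategy and organization of the paper}

In \cite{HKN,HHS,Mic,LN}, the spectral theorem reduces the problem to the singular values of a matrix with exponentially separated scales, and the Fan inequalities propagate relative errors. For $p\neq2$, there is no invariant finite dimensional subspace to reduce to. We use instead a retraction of the weighted de Rham complex onto the Thom--Smale complex. It comes from the linear theory of \cite{HS,BZ} for an auxiliary metric, and we prove that its homotopy operator is bounded on every $L^p$, uniformly in $h$ after rescaling. At exponentially small energies, the homotopy term is then negligible in relative terms.

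The nonlinearity only survives in a quotient norm on Morse cochains, which is determined by local computations. We bound it from above with almost closed Gaussian quasi-modes, and from below with almost coclosed ones. At a saddle point and for $p=2$, the former correspond to the differentials of the error function profiles used in \cite{BEGK,LN}. The last step is a separation of scales. It adapts the arguments on graded matrices of \cite{HHS}, \cite{Mic} and \cite[Section~5.4]{LN}, with quotient norms and duality in place of orthogonality.\medskip

\noindent
The retraction is built in Section~\ref{se.count}, where Theorem~\ref{th.count} is proved. Section~\ref{se.bar} introduces the bars and the finite dimensional problem. The quasi-modes are constructed in Section~\ref{se.quasi}. The main results are stated and proved in Section~\ref{se.asym}.

\section{On the number of small singular values}\label{se.count}

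From now on, $h$ is small enough, and $C,c$ denote positive constants independent of $h$. It is convenient to rescale the problem. We set
$$F:=\frac fh\,,\qquad D:=e^{-F}\,d\,e^{F}=h^{-1}d_{f,h}\,.$$
We denote by $\|\cdot\|_p$, $\langle\cdot,\cdot\rangle$ and $D^*$ the $L^p$ norm, the $L^2$ pairing and the adjoint of $D$ for the metric $g/h$. For an $\ell$-form $\omega$, one has
\begin{equation}\label{eq.scale}
\|\omega\|_p=h^{\frac\ell2-\frac n{2p}}\,\|\omega\|_{L^p}\,.
\end{equation}
Replacing $(d_{f,h},g)$ by $(D,g/h)$ in Definitions~\ref{de.eig} and~\ref{de.minmax} therefore divides all the singular values by $\sqrt h$. We write
$$\|\eta\|_\flat:=\inf\{\|\psi\|_p\,;\ \psi\in\Omega^k,\ D\psi=\eta\}\qquad\text{and}\qquad\hat s_j:=\mathsf s_j\big(\|\cdot\|_p/\|\cdot\|_\flat\big)=h^{-\frac12}s_{j,h}\,.$$

\subsection{Preliminary results}\label{se.prelim}

By the Morse lemma, each $z\in\sU_\ell$ has a neighbourhood $\mathsf V_z=\{|v|<r_0\}$, with coordinates $v=(v^+,v^-)\in\R^{n-\ell}\times\R^\ell$, in which
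\begin{equation}\label{eq.chart}
f=f(z)+\frac{|v^+|^2-|v^-|^2}2\qquad\text{and}\qquad g|_{v=0}=\sum_{i=1}^n\frac{dv_i^2}{|\mu_i|}\,.
\end{equation}
Here $\mu_1,\dots,\mu_n$ are the eigenvalues of $\Hess f(z)$, the negative ones coming last. We take the $\mathsf V_z$ pairwise disjoint, and we use the rescaled coordinates
$$Z=(X,Y):=h^{-\frac12}(v^+,v^-),\qquad dY:=dY_1\wedge\dots\wedge dY_\ell\,.$$

\noindent
We rely on the following classical facts.
\begin{itemize}
\item[(F1)] (Smale \cite{Sma}.) After decreasing $r_0$, there is a metric $g'$, equal to $\sum dv_i^2$ on each $\mathsf V_z$, for which $-\nabla f$ is Morse--Smale. We denote by $W^u(z)$ the unstable manifold of $z$ for this vector field, oriented by $dY$.
\item[(F2)] (Laudenbach \cite{Lau}.) Each $W^u(z)$ has finite volume. There are integers $\mathsf n(z,x)$, which vanish unless $f(x)<f(z)$, such that
$$\int_{W^u(z)}d\alpha=\sum_{x\in\sU_\ell}\mathsf n(z,x)\int_{W^u(x)}\alpha\qquad\text{for }z\in\sU_{\ell+1},\ \alpha\in\Omega^\ell .$$
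The spaces $C^\ell:=\R^{\sU_\ell}$, with $(\partial a)(z):=\sum_x\mathsf n(z,x)a(x)$, form the Thom--Smale complex. Integration over the unstable manifolds identifies its cohomology with $H^\bullet(M,\R)$.
\item[(F3)] (Witten \cite{Wit}, Helffer and Sj\"ostrand \cite{HS}.) There is $c_*\in(0,1]$ such that, for $h$ small, the Witten Laplacian of $(f,g')$ on $\ell$-forms has exactly $m_\ell$ eigenvalues in $[0,c_*h]$.
\end{itemize}
By (F2), the integer $r$ is the rank of $\partial:C^k\to C^{k+1}$. We write $|a|$ for the Euclidean norm on $C^\ell$, and $\mathbf 1_z$ for the indicator function of $z$.\medskip

\noindent
In the rest of this subsection and in the next one, norms and covariant derivatives refer to the metric $g'/h$. The resulting $L^p$ norms are uniformly equivalent to those of $g/h$, so that Propositions~\ref{pr.Lp} and~\ref{pr.retract} hold for both metrics. Let $D'$ be the adjoint of $D$ for $g'/h$. The operator $\Box:=DD'+D'D$ is $h^{-1}$ times the Witten Laplacian of $(f,g')$, and
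\begin{equation}\label{eq.weitz}
\Box=\nabla^*\nabla+\rho^2+\mathcal R\,,\qquad\rho:=\big(1+|\nabla F|^2\big)^{\frac12},
\end{equation}
where $\mathcal R$ is a uniformly bounded endomorphism. Since $\nabla^2F$ and $\nabla^3F$ are uniformly bounded, so are $\nabla\rho$ and $\nabla^2\rho$. Since $f$ is Morse, $\rho$ is at least $c$ times the distance to the critical set. Hence
\begin{equation}\label{eq.rho}
\|\rho^{-n-1}\|_1\le C\,.
\end{equation}

\begin{lemma}\label{le.apriori}
For every $N\ge0$ there is $C_N$ such that, for all $\lambda\in[0,1]$ and all smooth forms $u$,
\begin{align}
\|\rho^{N+2}u\|_\infty&\le C_N\big(\|\rho^N(\Box-\lambda)u\|_\infty+\|\mathbf 1_{\{\rho<C_N\}}u\|_1\big),\label{eq.ap1}\\
\|Du\|_\infty+\|D'u\|_\infty&\le C\big(\|\Box u\|_\infty+\|\rho^2u\|_\infty\big).\label{eq.ap2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq.weitz}, the form $w:=\rho^{N+2}u$ satisfies
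$$\nabla^*\nabla w+2(N+2)\nabla_{\nabla\ln\rho}\,w=\rho^{N+2}(\Box-\lambda)u-\rho^2w+O(|w|).$$
Consider a point where $|w|$ is maximal. There, the scalar product of the left-hand side with $w$ is nonnegative, so that $(\rho^2-C)|w|\le\rho^{N+2}|(\Box-\lambda)u|$. If $\rho^2\geq2C$ at this point, \eqref{eq.ap1} follows. Otherwise $\rho$ is bounded on the unit ball $B$ centred at this point. The metrics $g'/h$ have uniformly bounded geometry, so interior elliptic regularity bounds $|u|$ at the centre by $C(\|(\Box-\lambda)u\|_{L^\infty(B)}+\|u\|_{L^1(B)})$. This gives \eqref{eq.ap1} again.

Interior regularity also gives $\|\nabla u\|_\infty\le C(\|\nabla^*\nabla u\|_\infty+\|u\|_\infty)$. Together with \eqref{eq.weitz} and $|Du|+|D'u|\le C(|\nabla u|+\rho|u|)$, this proves \eqref{eq.ap2}.
\end{proof}

\noindent
Let $\Pi:=\mathbf 1_{[0,c_*]}(\Box)$, let $G$ be the inverse of $\Box$ on $\ker\Pi$, extended by $0$ on $\Ran\Pi$, and let $K:=D'G$. These operators preserve smooth forms, $\Pi$ and $G$ commute with $D$ and $D'$, and
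\begin{equation}\label{eq.hom0}
1-\Pi=DK+KD\,,\qquad\Pi K=0\,.
\end{equation}

\begin{proposition}\label{pr.Lp}
For all $p,q\in[1,\infty]$, one has $\|\Pi\omega\|_q+\|K\omega\|_p\le C\|\omega\|_p$.
\end{proposition}

\begin{proof}
By \eqref{eq.rho}, the sets $\{\rho<C_N\}$ have bounded volume. Thus, by \eqref{eq.ap1}, an $L^2$-normalized eigenform in $\Ran\Pi$ is $O(\rho^{-N})$ for every $N$. As the rank of $\Pi$ is bounded, we get
\begin{equation}\label{eq.Pi}
\|\rho^N\Pi\omega\|_\infty\le C'_N\|\omega\|_p\,.
\end{equation}
With \eqref{eq.rho}, this proves the bound on $\Pi$.

Let now $\phi$ be a smooth form supported in $\{\rho<C_0\}$, with $|\phi|\le1$. One has $\Box G\phi=(1-\Pi)\phi$ and $\|G\phi\|_2\le C$. Then \eqref{eq.ap1} with $N=n$ and \eqref{eq.Pi} give $|G\phi|\le C\rho^{-n-2}$, whence $\|G\phi\|_1\le C$. Since $G$ is symmetric, it follows that
$$\|\mathbf 1_{\{\rho<C_0\}}G\omega\|_1\le C\|\omega\|_\infty\,.$$
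Using \eqref{eq.ap1} with $N=0$ and then \eqref{eq.ap2}, we obtain $\|DG\omega\|_\infty+\|D'G\omega\|_\infty\le C\|\omega\|_\infty$ for smooth $\omega$. The operators $DG$ and $D'G$ are adjoint to each other. Both are therefore uniformly bounded on $L^1$, hence on $L^\infty$, and on every $L^p$ by interpolation.
\end{proof}

\subsection{A bounded retraction onto the Thom--Smale complex}

As in \cite{BZ}, we define, for $\omega\in\Omega^\ell$ and $z\in\sU_\ell$,
$$(P\omega)(z):=\int_{W^u(z)}e^{F-F(z)}\,\omega\,,\qquad\text{and}\qquad\partial_h:=e^{-F}\,\partial\,e^{F}.$$
By (F2), one has $PD=\partial_hP$ and $\partial_h=\Oe$. Since $f\le f(z)$ on $W^u(z)$, one also has $|P\omega|\le Ch^{-n/2}\|\omega\|_\infty$. Outside the disc $\{v^+=0\}\subset\mathsf V_z$, the function $f$ is at most $f(z)-r_0^2/2$ on $W^u(z)$. Therefore
\begin{equation}\label{eq.Ploc}
(P\omega)(z)=\int_{\mathsf V_z\cap\{X=0\}}e^{-\frac{|Y|^2}2}\,\omega+\Oe\|\omega\|_\infty\,.
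\end{equation}

\begin{proposition}\label{pr.retract}
Let $I:=P\Pi$. There are linear maps $J:C^\ell\to\Omega^\ell$ such that
\begin{equation}\label{eq.retract}
ID=\partial_hI,\quad DJ=J\partial_h,\quad IJ=1,\quad IK=0,\quad 1-JI=DK+KD,
\end{equation}
and, for every $p\in[1,\infty]$,
\begin{equation}\label{eq.bounds}
|I\omega|+\|K\omega\|_p\le C\|\omega\|_p\,,\qquad\|Ja\|_p\le C|a|\,.
\end{equation}
Moreover, $P-I=\partial_hPK+PKD$, and thus
\begin{equation}\label{eq.PI}
|I\omega-P\omega|\le Ce^{-\frac ch}\|\omega\|_\infty+Ch^{-\frac n2}\|D\omega\|_\infty\,.
\end{equation}
\end{proposition}

\begin{proof}
The last assertion is obtained by applying $P$ to \eqref{eq.hom0} and using Proposition~\ref{pr.Lp}.

Let $\chi\in C_c^\infty(\{|v|<r_0\})$ be equal to $1$ near $0$. For $z\in\sU_\ell$, set $e_z:=\pi^{-\ell/2}\chi(v)e^{-|Z|^2/2}dY$. Without the cut-off, this form is annihilated by $D$ and $D'$. Hence $De_z$ and $D'e_z$ are $\Oe$ in $L^2$ and in $L^\infty$, and the spectral theorem gives $\|(1-\Pi)e_z\|_2=\Oe$. The map $\Theta:a\mapsto\sum_za(z)\,\Pi e_z$ thus satisfies $C^{-1}|a|\le\|\Theta a\|_2\le C|a|$. By (F3), it is an isomorphism from $C^\ell$ onto $\Pi\Omega^\ell$.

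By \eqref{eq.PI} and \eqref{eq.Ploc}, one has $Ie_z=\mathbf 1_z+\Oe$, that is $P\Theta=1+\Oe$. So $P$ is an isomorphism of complexes from $\Ran\Pi$ onto $(C^\bullet,\partial_h)$, with inverse $J:=\Theta(P\Theta)^{-1}$. In particular $JI=\Pi$, and \eqref{eq.retract} follows from \eqref{eq.hom0}. Since $I=(P\Theta)\Theta^{-1}\Pi$ and $J=\Pi J$, the bounds \eqref{eq.bounds} follow from Proposition~\ref{pr.Lp}.
\end{proof}

\subsection{Proof of Theorem~\ref{th.count}}\label{se.proof1}

We return to the metric $g/h$. For $\eta\in\cE$, one has $I\eta\in\partial_hC^k$, and \eqref{eq.retract} gives
\begin{equation}\label{eq.prim}
\eta=D(Ja+K\eta)\qquad\text{whenever }\partial_ha=I\eta\,.
\end{equation}
In particular, for fixed $h$, the norm $\|\cdot\|_\flat$ is continuous for $\|\cdot\|_p$.\medskip

\noindent
\textbf{Step 1.} We prove item 1. The space $J\partial_hC^k\subset\cE$ has dimension $r$. If $\eta$ belongs to it and $D\psi=\eta$, then $\eta=JI\eta=J\partial_hI\psi$. Thus $\|\eta\|_p\le Ce^{-c/h}\|\eta\|_\flat$, and $\hat s_j\le Ce^{-c/h}$ for $j\le r$ by (i1). On the other hand, by (i3), an admissible subset of $\cE$ of index at least $r+1$ contains some $\eta$ with $I\eta=0$. Then $\|\eta\|_\flat\le\|K\eta\|_p\le C\|\eta\|_p$, so that $\hat s_{r+1}\geq1/C$.\medskip

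\noindent
\textbf{Step 2.} Let $1<p<\infty$. We prove the existence of the gap. Let $s\in h^{-1/2}\mathcal S_{p,h}$, and let $\psi$ solve $D^*(|D\psi|^{p-2}D\psi)=s^p|\psi|^{p-2}\psi$ with $\|\psi\|_p=1$. By Friedrichs' lemma, $\psi$ is a limit of smooth forms for the norm $\|\psi\|_p+\|D\psi\|_p$. We may therefore test the equation against $\psi$, and apply to $\psi$ any relation which is continuous for this norm. With $\xi:=s^{1-p}|D\psi|^{p-2}D\psi$, we get
\begin{equation}\label{eq.pair}
\|\psi\|_p=\|\xi\|_{p'}=1\,,\qquad\|D\psi\|_p=\|D^*\xi\|_{p'}=\langle D\psi,\xi\rangle=s\,.
\end{equation}
By \eqref{eq.retract} and \eqref{eq.bounds},
\begin{equation}\label{eq.key}
s=\langle J\partial_hI\psi,\xi\rangle+\langle KD\psi,D^*\xi\rangle=\langle J\partial_hI\psi,\xi\rangle+O(s^2).
\end{equation}
Hence $s\le Ce^{-c/h}+Cs^2$. So either $s\le2Ce^{-c/h}$ or $s\geq1/(2C)$.\medskip

\noindent
\textbf{Step 3.} It remains to check that the $\hat s_j$ are singular values when $1<p<\infty$. This is a standard argument, in which $h$ is fixed. Let $\overline\cE$ and $\mathcal Z$ be the closures in $L^p$ of $\cE$ and of $\Omega^k\cap\ker D$. Let $R\eta\in L^p/\mathcal Z$ be the class of a primitive of $\eta\in\cE$, so that $\|R\eta\|=\|\eta\|_\flat$. The operator $K$ is pseudodifferential of order $-1$. By \eqref{eq.prim}, $R$ thus extends to a compact operator on $\overline\cE$, which is injective because $DR\eta=\eta$. An admissible subset of $\overline\cE$ is sent into $\cE$ by odd continuous maps arbitrarily close to the identity, built with a finite partition of unity. By (i2), the min-max values on $\cE$ and on $\overline\cE$ coincide.

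The spaces $\overline\cE$ and $L^p/\mathcal Z$ are uniformly convex and uniformly smooth. Hence $\|R\eta\|^{-p}$ is an even $C^1$ function on the unit sphere of $\overline\cE$, and it satisfies the Palais--Smale condition by compactness of $R$. Its min-max values are therefore critical values, see \cite[Chapter~4]{PAO}. Let $\eta$ be a critical point at the level $\hat s_j^{\,p}$, and let $\psi$ be the element of least norm in the class $R\eta$. Then $D\psi=\eta$, and criticality means that
$$\langle|\eta|^{p-2}\eta,D\phi\rangle=\hat s_j^{\,p}\,\langle|\psi|^{p-2}\psi,\phi\rangle\qquad\text{for every }\phi\in\Omega^k .$$
This is the eigenvalue equation. Theorem~\ref{th.count} is proved.

\section{Study of the bars of the function $f$}\label{se.bar}

In this section, we put $\partial$ in normal form, and we attach a finite dimensional problem to each bar length. Nothing here depends on $h$.

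\subsection{An adapted basis}

For $a\in C^\ell\setminus\{0\}$, let $f(a)$ be the minimum of $f$ on the support of $a$, and let $\bar a:=a\,\mathbf 1_{\{f=f(a)\}}$ be the leading part of $a$. The next lemma is Barannikov's normal form \cite{Bar}; see \cite{UZ} for its interpretation as a singular value decomposition.

\begin{lemma}\label{le.bar}
There is a basis $(a_1,\dots,a_{m_k})$ of $C^k$, with rational entries, such that the cochains $b_j:=\partial a_j$ have the following properties.
\begin{enumerate}
\item One has $b_j=0$ if and only if $j>r$.
\item Each of the families $(\bar a_j)_{j\le m_k}$ and $(\bar b_j)_{j\le r}$ is linearly independent.
\item The numbers $E_j:=f(b_j)-f(a_j)$ satisfy $E_1\geq\dots\geq E_r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order $\sU_k$ and $\sU_{k+1}$ so that $f$ is nondecreasing, and call pivot of a nonzero cochain the first point of its support. Run through the points $x\in\sU_k$ from the last to the first. Start with $a=\mathbf 1_x$. As long as $\partial a$ has the same pivot as $\partial a'$ for a cochain $a'$ built earlier, subtract from $a$ the multiple of $a'$ which cancels this entry of $\partial a$. The process stops, and the pivot of $a$ is still $x$.

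We obtain $m_k$ cochains with distinct pivots, whose nonzero coboundaries have distinct pivots. Cochains with distinct pivots are linearly independent, and $a$ and $\bar a$ have the same pivot. After relabelling, this gives items 1 and 2 and the ordering in item 3. The positivity of $E_j$ comes from (F2).
\end{proof}

\noindent
For $j\le r$, let $x_j$ and $z_j$ be the pivots of $a_j$ and $b_j$. The intervals $[f(x_j),f(z_j))$ are the bounded bars of $f$ in degree $k$, see \cite{Bar,UZ}. We set
$$\kappa_j:=\frac{b_j(z_j)}{a_j(x_j)}\quad\text{for }j\le r\,,\qquad\text{and}\qquad E_j:=+\infty\quad\text{for }r<j\le m_k\,.$$

\begin{remark}\label{re.kappa}
Let $k=0$ and let the bar $j$ be simple. Here $\partial a(z)$ is the difference of the values of $a$ at the two ends of $W^u(z)$. So $a_j$ is constant on the set of minima of each connected component of $\{f<f(z_j)\}$. By the usual description of the bar code in degree $0$, the point $z_j$ joins the component whose lowest point is $x_j$ to a component containing a lower minimum. On the latter $a_j$ vanishes, and thus $|\kappa_j|=1$.
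\end{remark}

\subsection{The finite dimensional problem}

With the weights \eqref{eq.w}, we equip $C^\ell$ with the norm
$$|a|_p:=\big\|\big(\sw_p(z)\,a(z)\big)_{z\in\sU_\ell}\big\|_{\ell^p}\,.$$

\begin{definition}\label{de.AB}
Let $E\in\{E_1,\dots,E_r\}$, and write $\cJ_E:=\{j\,;\,E_j=E\}=\{j_E+1,\dots,j_E+n_E\}$. For $t\in\R^{\cJ_E}$, we set
\begin{align*}
\sA_E(t)&:=\min\Big\{\Big|\sum_{j\in\cJ_E}t_j\bar a_j+a\Big|_p\ ;\ a\in\Span(\bar a_j\,;\,E_j>E)\Big\},\\
\sB_E(t)&:=\min\Big\{\Big|\sum_{j\in\cJ_E}t_j\bar b_j+b\Big|_p\ ;\ b\in\Span(\bar b_j\,;\,E_j<E)\Big\}.
\end{align*}
These are norms by Lemma~\ref{le.bar}, and we denote by $\sA_E^*$ and $\sB_E^*$ the dual norms. We define $\sigma_{j_E+i}:=\mathsf s_i(\sB_E/\sA_E)$ for $1\le i\le n_E$. Finally, $\Sigma_E$ is the set of the $\sigma>0$ for which there are $t,\tau\in\R^{\cJ_E}$ with
$$\sA_E(t)=\sB_E^*(\tau)=1\qquad\text{and}\qquad\sB_E(t)=\sA_E^*(\tau)=t\cdot\tau=\sigma\,.$$
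\end{definition}

\noindent
For $1<p<\infty$, both norms are $C^1$ outside the origin, and $\Sigma_E$ is the set of critical values of $\sB_E/\sA_E$.

\begin{remark}\label{re.simple}
If the bar $j$ is simple, then $\bar a_j=a_j(x_j)\mathbf 1_{x_j}$ and $\bar b_j=b_j(z_j)\mathbf 1_{z_j}$. By linear independence, the other $\bar a_i$ vanish at $x_j$ and the other $\bar b_i$ vanish at $z_j$. The minima in Definition~\ref{de.AB} are then attained at $a=0$ and $b=0$, which gives \eqref{eq.simple}.

At the opposite extreme, let $k=0$ and let $f$ be constant on $\sU_0$ and on $\sU_1$. There is then only one length $E$. For $1<p<\infty$, the numbers $\sigma^p$ with $\sigma\in\Sigma_E$ are the nonzero eigenvalues of the $p$-Laplacian of the graph with vertices $\sU_0$, edges $\sU_1$ and weights $\sw_p^{\,p}$.
\end{remark}

\section{Quasi-modal construction}\label{se.quasi}

We associate with each critical point an almost closed form and an almost coclosed form which nearly realize equality in H\"older's inequality. The construction depends on an exponent $q\in(1,\infty)$. It will be used with $q=p$ when $1<p<\infty$, and with $q\to p$ otherwise. We set
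$$\Gamma_{p,\ell}:=\Big(\frac{2\pi}p\Big)^{\frac n{2p}}\Big(\frac{\beta_p}{2\pi}\Big)^{\frac\ell2}\quad\text{for }p<\infty\,,\qquad\Gamma_{\infty,\ell}:=(2\pi)^{-\frac\ell2}.$$
In the whole section, $z\in\sU_\ell$, $q\in(1,\infty)$ and an integer $N\geq0$ are fixed, and $\varepsilon:=\sqrt h$.

\subsection{Formal solution near a critical point}

In the coordinates $Z$, the metric $g/h$ is $\sum g_{ij}(\varepsilon Z)\,dZ_i\,dZ_j$, where the $g_{ij}(v)$ are the coefficients of $g$. Let
$$\gamma(Z):=\exp\Big(-\frac{|X|^2}2-\frac{|Y|^2}{2(q-1)}\Big).$$
Then $e^{F-F(z)}\gamma=e^{-q'|Y|^2/2}$ and $\gamma^q=e^{-(q|X|^2+q'|Y|^2)/2}$. Consequently
\begin{equation}\label{eq.fd}
D(\gamma\,\alpha)=\gamma\,\fd\alpha\,,\qquad\text{where}\quad\fd:=\sum_idX_i\wedge\partial_{X_i}+\sum_idY_i\wedge(\partial_{Y_i}-q'Y_i).
\end{equation}
We denote by a dot the scalar product for which the monomials $dX_\iota\wedge dY_{\iota'}$ are orthonormal. For this product and the measure $\gamma^qdZ$, the adjoint of $\fd$ is
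$$\fd^\dagger=\sum_i\mathbf i_{\partial_{X_i}}(qX_i-\partial_{X_i})-\sum_i\mathbf i_{\partial_{Y_i}}\partial_{Y_i}\,.$$
The constant form $dY$ is annihilated by $\fd$ and by $\fd^\dagger$.

For an $\ell$-covector $\alpha$, let
$$\Phi(v,\alpha):=\frac1q\,|\alpha|_{g(v)}^q\sqrt{\det g(v)}\,,$$
and let $\Phi'$ be its gradient in $\alpha$ for the dot product. The function $\Phi$ is smooth near $(0,dY)$. Since $g(0)$ is diagonal, $\Phi'(0,dY)$ is a multiple of $dY$. For the same reason, and because $q>1$, the Hessian $\mathsf H$ of $\Phi(0,\cdot)$ at $dY$ is diagonal in the basis of monomials, with positive entries.

\begin{lemma}\label{le.formal}
There are $(\ell-1)$-forms $Q_1,\dots,Q_N$ with polynomial coefficients such that the coefficients of $\fd Q_m$ have the parity of $m$, and such that
$$\alpha_\varepsilon:=dY+\sum_{m=1}^N\varepsilon^m\,\fd Q_m$$
has the following property: the Taylor coefficients $R_0,\dots,R_N$ of $\varepsilon\mapsto\Phi'(\varepsilon Z,\alpha_\varepsilon(Z))$ at $\varepsilon=0$ satisfy $\fd^\dagger R_m=0$.
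\end{lemma}

\begin{proof}
There is nothing to prove when $\ell=0$. Let $H_{\mathbf m}$, $\mathbf m\in\mathbb N^n$, be the Hermite polynomials of the weight $\gamma^q$. Let $\mathcal P_i$ be the span of the forms $H_{\mathbf m}\,dX_\iota\wedge dY_{\iota'}$ such that
$$|\mathbf m|+|\iota|+\ell-|\iota'|=i\,.$$
The spaces $\mathcal P_i$ are finite dimensional and mutually orthogonal, and their sum is the space of polynomial forms. The operator $\partial_{X_i}$ lowers $|\mathbf m|$ by one, and $\partial_{Y_i}-q'Y_i$ raises it by one. Hence $\fd$ and $\fd^\dagger$ preserve each $\mathcal P_i$, and so does $\mathsf H$ on $\ell$-forms. For an $\ell$-form one has $i=|\mathbf m|+2|\iota|$, so that the $\ell$-forms in $\mathcal P_i$ have the parity of $i$. On the $(\ell-1)$-forms of $\mathcal P_i$, the symmetric operator $\fd^\dagger\mathsf H\fd$ has the same kernel as $\fd$. It therefore has the same range as $\fd^\dagger$.

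We now argue by induction. The form $R_0$ is a constant multiple of $dY$. For $m\geq1$, one has $R_m=\mathsf H\fd Q_m+S_m$, where $S_m$ is a polynomial form determined by $Q_1,\dots,Q_{m-1}$. By the induction hypothesis, $\varepsilon Z$ and the coefficients of $\sum_{i<m}\varepsilon^i\fd Q_i$ are invariant under $(\varepsilon,Z)\mapsto(-\varepsilon,-Z)$. So $S_m$ has the parity of $m$. By the first paragraph, the equation $\fd^\dagger\mathsf H\fd Q_m=-\fd^\dagger S_m$ has a solution in the sum of the $\mathcal P_i$ with $i\equiv m$ modulo $2$.
\end{proof}

\subsection{The quasi-modes and their norms}

Choose $\delta>0$ so small that $\varepsilon Z$ and all the $\varepsilon^m\fd Q_m$ tend to $0$ uniformly on $\{|Z|\le h^{-\delta}\}$. Let $\chi_h(Z):=\chi_0(h^\delta Z)$, where $\chi_0\in C_c^\infty(\{|Z|<1\},[0,1])$ equals $1$ near $0$.

\begin{definition}\label{de.quasi}
The quasi-modes of order $N$ and exponent $q$ at $z$ are the smooth $\ell$-forms, supported in $\mathsf V_z$,
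$$\omega_z:=\Big(\frac{q'}{2\pi}\Big)^{\frac\ell2}\chi_h\,\gamma\,\alpha_\varepsilon\qquad\text{and}\qquad\xi_z:=\theta_h\,\chi_h\,\gamma^{q-1}\,|\alpha_\varepsilon|^{q-2}\alpha_\varepsilon\,,$$
where $|\cdot|$ is the pointwise norm of $g/h$, and $\theta_h>0$ is chosen so that $\langle\omega_z,\xi_z\rangle=1$.
\end{definition}

\begin{proposition}\label{pr.quasi}
The quasi-modes have the following properties.
\begin{enumerate}
\item For every $p\in[1,\infty]$, one has $\|\omega_z\|_p+\|\xi_z\|_{p'}\le C$, and
$$\|D\omega_z\|_p=O(h^\infty),\qquad I\omega_z=\mathbf 1_z+O(h^\infty),\qquad\|D^*\xi_z\|_{p'}=O(\varepsilon^{N+1}).$$
\item One has $\|\omega_z\|_q\|\xi_z\|_{q'}=1+O(h^\infty)$ and, for some real numbers $c_{z,m}$,
$$\|\omega_z\|_q=\Gamma_{q,\ell}\,\sw_q(z)\Big(1+\sum_{1\le m\le N/2}c_{z,m}h^m+O(\varepsilon^{N+1})\Big).$$
\item For $p\in\{1,\infty\}$,
$$\lim_{q\to p}\lim_{h\to0}\|\omega_z\|_p=\lim_{q\to p}\lim_{h\to0}\|\xi_z\|_{p'}^{-1}=\Gamma_{p,\ell}\,\sw_p(z).$$
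\end{enumerate}
\end{proposition}

\begin{proof}
All the terms supported in $\{\chi_h\neq1\}$ are $O(h^\infty)$, because of the Gaussian factors. We write $\Lambda_\pm$ for $\Lambda_\pm(z)$. By \eqref{eq.chart},
\begin{equation}\label{eq.g0}
|dY|_{g(0)}=\Lambda_-^{\frac12}\qquad\text{and}\qquad\sqrt{\det g(0)}=(\Lambda_+\Lambda_-)^{-\frac12}.
\end{equation}
So $\theta_h$ has a positive limit. In the coordinates $Z$ and in every $L^p(\R^n)$, one finds
\begin{equation}\label{eq.lim}
\omega_z\to\Big(\frac{q'}{2\pi}\Big)^{\frac\ell2}\gamma\,dY\qquad\text{and}\qquad\xi_z\to\Big(\frac{\Lambda_+}{\Lambda_-}\Big)^{\frac12}\Big(\frac q{2\pi}\Big)^{\frac{n-\ell}2}\gamma^{q-1}\,dY .
\end{equation}

\noindent
\textbf{Step 1.} We prove item 1. The first bound follows from \eqref{eq.lim}. The bound on $D\omega_z$ follows from \eqref{eq.fd} and $\fd\alpha_\varepsilon=0$. Next, $e^{-q'|Y|^2/2}\fd Q_m=d(e^{-q'|Y|^2/2}Q_m)$ has integral zero over $\{X=0\}$. Thus \eqref{eq.Ploc} gives $P\omega_z=\mathbf 1_z+O(h^\infty)$, and \eqref{eq.PI} gives the same for $I\omega_z$. Finally, for $\phi\in\Omega^{\ell-1}$,
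$$\langle\xi_z,D\phi\rangle=\theta_h\int\chi_h\,\Phi'(\varepsilon Z,\alpha_\varepsilon)\cdot\fd(\gamma^{-1}\phi)\,\gamma^q\,dZ=\theta_h\int\gamma^{q-1}\,\fd^\dagger\big(\chi_h\Phi'(\varepsilon Z,\alpha_\varepsilon)\big)\cdot\phi\ dZ .$$
By Taylor's formula, $\Phi'(\varepsilon Z,\alpha_\varepsilon)-\sum_{m\le N}\varepsilon^mR_m$ and its first derivatives in $Z$ are bounded by $C\varepsilon^{N+1}(1+|Z|)^C$ on the support of $\chi_h$. Lemma~\ref{le.formal} then gives the bound on $D^*\xi_z$.\medskip

\noindent
\textbf{Step 2.} We prove item 2. On $\{\chi_h=1\}$, the form $\xi_z$ is a constant multiple of $|\omega_z|^{q-2}\omega_z$. This is the equality case in H\"older's inequality, whence the first relation. For the second one, we write
$$\|\omega_z\|_q^q=\Big(\frac{q'}{2\pi}\Big)^{\frac{q\ell}2}\int\chi_h^q\ q\,\Phi(\varepsilon Z,\alpha_\varepsilon)\,\gamma^q\,dZ$$
and we expand $\Phi(\varepsilon Z,\alpha_\varepsilon)$ to order $N$. The coefficient of $\varepsilon^m$ is a polynomial with the parity of $m$, so the odd orders do not contribute. By \eqref{eq.g0}, the leading term is
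$$\Big(\frac{q'}{2\pi}\Big)^{\frac{q\ell}2}\Lambda_-^{\frac q2}\,(\Lambda_+\Lambda_-)^{-\frac12}\Big(\frac{2\pi}q\Big)^{\frac{n-\ell}2}\Big(\frac{2\pi}{q'}\Big)^{\frac\ell2}=\big(\Gamma_{q,\ell}\,\sw_q(z)\big)^q .$$

\noindent
\textbf{Step 3.} We prove item 3. From \eqref{eq.g0} and \eqref{eq.lim}, as $h\to0$,
\begin{align*}
\|\omega_z\|_1&\to q^{\frac\ell2}\,(2\pi)^{\frac{n-\ell}2}\Lambda_+^{-\frac12},&\|\xi_z\|_\infty^{-1}&\to q^{-\frac{n-\ell}2}\,(2\pi)^{\frac{n-\ell}2}\Lambda_+^{-\frac12},\\
\|\omega_z\|_\infty&\to(q')^{\frac\ell2}\,(2\pi)^{-\frac\ell2}\Lambda_-^{\frac12},&\|\xi_z\|_1^{-1}&\to(q')^{-\frac{n-\ell}2}\,(2\pi)^{-\frac\ell2}\Lambda_-^{\frac12}.
\end{align*}
It remains to let $q\to1$ in the first line and $q'\to1$ in the second one.
\end{proof}

\section{Asymptotic equivalents of the small singular values}\label{se.asym}

\subsection{An effective norm on Morse cochains}

Let $p\in[1,\infty]$. For $a\in C^\ell$, we define
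\begin{equation}\label{eq.N}
\sN_h(a):=\inf\big\{\|Ja+D\phi\|_p\ ;\ \phi\in\Omega^{\ell-1},\ I\phi=0\big\}.
\end{equation}
Since $I(Ja+D\phi)=a$ for such $\phi$, the bounds \eqref{eq.bounds} show that $\sN_h$ is a norm and that
\begin{equation}\label{eq.Nequiv}
C^{-1}|a|\le\sN_h(a)\le C|a|\,.
\end{equation}
The point of the next lemma is that the leading constants are exactly $1$.

\begin{lemma}\label{le.N}
Let $\omega\in\Omega^\ell$, $a\in C^\ell$, and let $\xi\in L^{p'}$ be an $\ell$-form such that $D^*\xi\in L^{p'}$. Then
\begin{align}
\sN_h(I\omega)&\le\|\omega\|_p+C\|D\omega\|_p\,,\label{eq.Nup}\\
|\langle Ja,\xi\rangle|&\le\big(\|\xi\|_{p'}+C\|D^*\xi\|_{p'}\big)\,\sN_h(a).\label{eq.Nlow}
\end{align}
\end{lemma}

\begin{proof}
The first inequality follows from $JI\omega+DK\omega=\omega-KD\omega$ and $IK=0$. For the second one, let $\omega=Ja+D\phi$ with $I\phi=0$. Then $D\phi=DKD\phi$ by \eqref{eq.retract}, and $\|KD\phi\|_p\le C\|\omega-JI\omega\|_p\le C\|\omega\|_p$. Hence
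$$|\langle Ja,\xi\rangle|=|\langle\omega,\xi\rangle-\langle KD\phi,D^*\xi\rangle|\le\big(\|\xi\|_{p'}+C\|D^*\xi\|_{p'}\big)\|\omega\|_p\,,$$
and we take the infimum over $\phi$.
\end{proof}

\begin{proposition}\label{pr.N}
Uniformly in $a\in C^\ell$, one has $\sN_h(a)=\Gamma_{p,\ell}\,|a|_p\,(1+\epsilon_p(h))$. If $1<p<\infty$, each $\sN_h(\mathbf 1_z)$ has a complete asymptotic expansion in powers of $h$, and
\begin{equation}\label{eq.Ndiag}
\sN_h(a)=\big\|\big(\sN_h(\mathbf 1_z)\,a(z)\big)_z\big\|_{\ell^p}\,\big(1+O(h^\infty)\big).
\end{equation}
\end{proposition}

\begin{proof}
Take quasi-modes of order $N$ and exponent $q$. For $a,a'\in C^\ell$, let $\omega=\sum a(z)\omega_z$ and $\xi=\sum a'(z)\xi_z$. In each sum, the supports are disjoint. By item 1 of Proposition~\ref{pr.quasi}, $I\omega=a+O(h^\infty)|a|$. So \eqref{eq.Nup} and \eqref{eq.Nequiv} give
\begin{equation}\label{eq.N1}
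\sN_h(a)\le\big\|\big(\|\omega_z\|_p\,a(z)\big)_z\big\|_{\ell^p}+O(h^\infty)|a|\,.
\end{equation}
Moreover, by \eqref{eq.retract} and \eqref{eq.Nlow},
\begin{align*}
\sum_za(z)a'(z)=\langle\omega,\xi\rangle&=\langle JI\omega,\xi\rangle+\langle K\omega,D^*\xi\rangle+\langle KD\omega,\xi\rangle\\
&\le\big\|\big(\|\xi_z\|_{p'}\,a'(z)\big)_z\big\|_{\ell^{p'}}\,\sN_h(a)+Ch^{\frac{N+1}2}|a|\,|a'|\,.
\end{align*}
Since $\|\xi_z\|_{p'}\geq\|\omega_z\|_p^{-1}\geq c$, optimizing over $a'$ leads to
\begin{equation}\label{eq.N2}
\sN_h(a)\geq\big\|\big(\|\xi_z\|_{p'}^{-1}\,a(z)\big)_z\big\|_{\ell^p}-Ch^{\frac{N+1}2}|a|\,.
\end{equation}
If $1<p<\infty$, we take $q=p$. All the statements then follow from \eqref{eq.N1}, \eqref{eq.N2} and item~2 of Proposition~\ref{pr.quasi}, since $N$ is arbitrary. If $p\in\{1,\infty\}$, we take $N=0$, we let $h\to0$ and then $q\to p$, and we use item 3.
\end{proof}

\subsection{Separation of the scales}

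With the notation of Lemma~\ref{le.bar}, we set
$$a_j^h:=e^{\frac{f(a_j)-f}h}\,a_j\quad(j\le m_k)\qquad\text{and}\qquad b_j^h:=e^{\frac{f(b_j)-f}h}\,b_j\quad(j\le r).$$
Then $\partial_ha_j^h=0$ for $j>r$, and
\begin{equation}\label{eq.diag}
a_j^h=\bar a_j+\Oe,\qquad b_j^h=\bar b_j+\Oe,\qquad\partial_ha_j^h=e^{-\frac{E_j}h}\,b_j^h\quad(j\le r).
\end{equation}
By \eqref{eq.Nequiv} and item 2 of Lemma~\ref{le.bar}, the $\sN_h$-norm of a linear combination of the $a_j^h$, or of the $b_j^h$, is uniformly equivalent to the Euclidean norm of its coefficients. We use this fact freely below.

Let $\sA_{E,h}$ and $\sB_{E,h}$ be the norms obtained by replacing $|\cdot|_p$, $\bar a_j$, $\bar b_j$ with $\sN_h$, $a_j^h$, $b_j^h$ in Definition~\ref{de.AB}. By Proposition~\ref{pr.N} and \eqref{eq.diag},
\begin{equation}\label{eq.ABh}
\sA_{E,h}=\Gamma_{p,k}\,\sA_E\,(1+\epsilon_p(h)),\qquad\sB_{E,h}=\Gamma_{p,k+1}\,\sB_E\,(1+\epsilon_p(h)),\qquad\frac{\Gamma_{p,k+1}}{\Gamma_{p,k}}=\sqrt{\frac{\beta_p}{2\pi}}\,.
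\end{equation}
We now reduce the spectral problem to these two norms, with exponentially small errors. We need an elementary case of the Bartle--Graves selection theorem.

\begin{lemma}\label{le.section}
Let $\pi$ be a continuous linear map from a normed space onto $\R^m$, let $\sB$ be the quotient norm on $\R^m$, and let $\delta>0$. Then $\pi$ has an odd continuous right inverse $\Upsilon$ such that $\|\Upsilon(t)\|\le(1+\delta)\sB(t)$.
\end{lemma}

\begin{proof}
Near each point of the sphere $\{\sB=1\}$, there is an affine right inverse whose values have norm less than $1+\delta$. Glue finitely many of them with a partition of unity, take the odd part, and extend by homogeneity.
\end{proof}

\begin{proposition}\label{pr.minmax}
Let $1\le p\le\infty$, $E\in\{E_1,\dots,E_r\}$ and $1\le i\le n_E$. Then
$$\hat s_{j_E+i}=e^{-\frac Eh}\ \mathsf s_i(\sB_{E,h}/\sA_{E,h})\,\big(1+\Oe\big).$$
\end{proposition}

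\begin{proof}
Lemma~\ref{le.section} is used twice, with $\delta=e^{-1/h}$. Recall that $C^{-1}\le\sB_{E,h}/\sA_{E,h}\le C$.\medskip

\noindent
\textbf{Step 1. Upper bound.} Consider the space of the $\eta\in\cE$ such that $I\eta\in\Span(b_j^h\,;\,E_j\le E)$, with the norm $\|\cdot\|_p$. Let $\pi\eta\in\R^{\cJ_E}$ be the vector of the coefficients of the $b_j^h$, $j\in\cJ_E$, in $I\eta$. The quotient norm is $\sB_{E,h}$. Indeed, $\sN_h(I\eta)\le\|\eta\|_p$ by \eqref{eq.Nup}, and the forms $Jb+D\phi$ of \eqref{eq.N} belong to $\cE$ when $b\in\partial_hC^k$. Let $\Upsilon$ be given by Lemma~\ref{le.section}.

By (i2), $\mathsf s_i(\sB_{E,h}/\sA_{E,h})$ can be computed with subsets of $\{\sA_{E,h}=1\}$. Let $\cA$ be such a set, with $\ind\cA\geq i$, and let $\sigma:=\max_\cA\sB_{E,h}$. By (i4) and (i2), the set
$$\tilde\cA:=\big\{(t,y)=(\theta t_0,(1-\theta)y_0)\ ;\ t_0\in\cA,\ y_0\in\mathbb S^{j_E-1},\ \theta\in[0,1]\big\}$$
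has index at least $j_E+i$ (if $j_E=0$, we take $\tilde\cA=\cA$ and $\theta=1$). For $(t,y)\in\tilde\cA$, set
$$\eta:=e^{-\frac Eh}\,\Upsilon(t)+\sum_{j\le j_E}y_j\,e^{-\frac{E_j}h}Jb_j^h\ \in\ \cE .$$
The map $(t,y)\mapsto\eta$ is odd and continuous, $I\eta\neq0$, and $\|\eta\|_p\le e^{-E/h}\big(\theta\sigma+\Oe\big)$.

Let $D\psi=\eta$, so that $\partial_hI\psi=I\eta$. By \eqref{eq.diag}, the coefficient of $a_j^h$ in $I\psi$ is $y_j$ if $j\le j_E$, it is $t_j$ if $j\in\cJ_E$, and it is $\Oe$ if $E_j<E$. Since $\sA_{E,h}(t)=\theta$ and $|t|+|y|$ is bounded from below, there is $c'>0$ such that
$$\sN_h(I\psi)\geq\max(\theta,c')-\Oe .$$
By \eqref{eq.Nup}, the same lower bound holds for $\|\psi\|_p$, and thus for $\|\eta\|_\flat$. Hence $\|\eta\|_p/\|\eta\|_\flat\le e^{-E/h}\sigma\,(1+\Oe)$, and the upper bound follows from (i2).\medskip

\noindent
\textbf{Step 2. Lower bound.} Let $\cA\subset\cE$ be admissible with $\ind\cA\geq j_E+i$, and let $s$ be the maximum of $\|\eta\|_p/\|\eta\|_\flat$ on $\cA$. By Step 1, we may assume that $s\le Ce^{-E/h}$. For $\eta\in\cE$, write
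$$I\eta=\sum_{j\le r}t_j(\eta)\,e^{-\frac{E_j}h}\,b_j^h\,,\qquad\text{so that}\quad|t_j(\eta)|\le Ce^{\frac{E_j}h}\|\eta\|_p\,,$$
and set $t(\eta):=(t_j(\eta))_{j\in\cJ_E}$. Lemma~\ref{le.section}, applied to $\Span(a_j^h\,;\,E_j\geq E)$ with the norm $\sN_h$, provides an odd continuous map
$$\Upsilon(t)=\sum_{j\in\cJ_E}t_j\,a_j^h+\sum_{E_j>E}y_j(t)\,a_j^h\qquad\text{with}\quad\sN_h(\Upsilon(t))\le(1+\delta)\sA_{E,h}(t).$$
By (i3), the set $\cA':=\{\eta\in\cA\,;\ t_j(\eta)=y_j(t(\eta))\text{ for all }j\le j_E\}$ has index at least $i$.

Let $\eta\in\cA'$ and $t=t(\eta)$. The cochain $a:=\Upsilon(t)+\sum_{E_j<E}t_j(\eta)a_j^h$ satisfies $\partial_ha=I\eta$. By \eqref{eq.prim}, every form $Ja+D\phi+K\eta$ is a primitive of $\eta$. Therefore
$$\|\eta\|_\flat\le\sN_h(a)+C\|\eta\|_p\le(1+\delta)\sA_{E,h}(t)+Ce^{\frac{E-c}h}\|\eta\|_p\le(1+\delta)\sA_{E,h}(t)+Ce^{-\frac ch}\|\eta\|_\flat\,.$$
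In particular $t\ne0$. Moreover, for $j\le j_E$ one has $|t_j(\eta)|=|y_j(t)|\le C|t|\le Ce^{E/h}\|\eta\|_p$. Hence
$$e^{-\frac Eh}\,\sB_{E,h}(t)\le\sN_h(I\eta)+C\sum_{j\le j_E}|t_j(\eta)|\,e^{-\frac{E_j}h}\le\|\eta\|_p\,\big(1+\Oe\big).$$
So $t(\cA')$ is an admissible set of index at least $i$, on which $\sB_{E,h}/\sA_{E,h}\le s\,e^{E/h}(1+\Oe)$. This gives the lower bound.
\end{proof}

\noindent
The next proposition deals with arbitrary singular values. It uses no variational characterization.

\begin{proposition}\label{pr.all}
Let $1<p<\infty$. There is $c_0>0$ with the following property. For every $s\in h^{-1/2}\mathcal S_{p,h}$ such that $s\le c_0$, there are $E\in\{E_1,\dots,E_r\}$ and $t,\tau\in\R^{\cJ_E}$ such that $\sigma:=s\,e^{E/h}$ belongs to $[C^{-1},C]$ and, with $\delta_h:=Ce^{-c/h}$,
\begin{equation}\label{eq.approx}
\sA_{E,h}(t),\ \sB_{E,h}^*(\tau)\le1+\delta_h\,,\qquad\sB_{E,h}(t),\ \sA_{E,h}^*(\tau)\le\sigma+\delta_h\,,\qquad t\cdot\tau\geq\sigma-\delta_h\,.
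\end{equation}
\end{proposition}

\begin{proof}
Let $(\psi,\xi)$ be as in \eqref{eq.pair}. Write $I\psi=\sum_{j\le m_k}t_ja_j^h$, and set $\tau_j:=\langle Jb_j^h,\xi\rangle$ for $j\le r$. We apply \eqref{eq.Nup} to $\psi$ and to $D\psi$, by approximation, and \eqref{eq.Nlow} to $\xi$ and to $D^*\xi$. For all $a\in C^k$ and $b\in C^{k+1}$, this gives
\begin{align}
\sN_h(I\psi)&\le1+Cs\,,&\sN_h(\partial_hI\psi)&\le s\,,\label{eq.four1}\\
|\langle Jb,\xi\rangle|&\le(1+Cs)\,\sN_h(b)\,,&|\langle J\partial_ha,\xi\rangle|&\le s\,\sN_h(a)\,.\label{eq.four2}
\end{align}

\noindent
\textbf{Step 1. Choice of $E$.} For $j\le r$, let $\varrho_j:=s\,e^{E_j/h}$. By \eqref{eq.diag}, \eqref{eq.four1} and \eqref{eq.four2},
\begin{equation}\label{eq.tj}
|t_j|+|\tau_j|\le C\min(1,\varrho_j).
\end{equation}
Dividing \eqref{eq.key} by $s$, we obtain
\begin{equation}\label{eq.sum}
\sum_{j\le r}\frac{t_j\tau_j}{\varrho_j}=1+O(s),\qquad\text{where}\quad\frac{|t_j\tau_j|}{\varrho_j}\le C\min\big(\varrho_j,\varrho_j^{-1}\big).
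\end{equation}
If $c_0$ is small, the sum is at least $1/2$. So some $\varrho_j$ belongs to $[C^{-1},C]$. We set $E:=E_j$, $t:=(t_j)_{j\in\cJ_E}$ and $\tau:=(\tau_j)_{j\in\cJ_E}$. Then $s=\Oe$, and the terms of \eqref{eq.sum} with $E_j\neq E$ are $\Oe$. Hence $t\cdot\tau=\sigma+\Oe$. By \eqref{eq.tj}, one also has
\begin{equation}\label{eq.small}
|t_j|+|\tau_j|=\Oe\qquad\text{when }E_j<E\,.
\end{equation}

\noindent
\textbf{Step 2. Bounds on $t$.} Remove from $I\psi$ the terms with $E_j<E$, which are $\Oe$ by \eqref{eq.small}. What remains is a competitor in the definition of $\sA_{E,h}(t)$. Likewise, remove from
$$e^{\frac Eh}\,\partial_hI\psi=\sum_{j\le r}e^{\frac{E-E_j}h}\,t_j\,b_j^h$$
the terms with $E_j>E$, which are $\Oe$. What remains is a competitor for $\sB_{E,h}(t)$. The two bounds on $t$ now follow from \eqref{eq.four1}.\medskip

\noindent
\textbf{Step 3. Bounds on $\tau$.} Let $t'\in\R^{\cJ_E}$. Choose
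$$b=\sum_{j\in\cJ_E}t'_j\,b_j^h+\sum_{E_j<E}y_j\,b_j^h\qquad\text{and}\qquad a=\sum_{j\in\cJ_E}t'_j\,a_j^h+\sum_{E_j>E}y'_j\,a_j^h$$
such that $\sN_h(b)=\sB_{E,h}(t')$ and $\sN_h(a)=\sA_{E,h}(t')$. All the coefficients are $O(|t'|)$. By \eqref{eq.small} and \eqref{eq.diag} respectively,
$$\langle Jb,\xi\rangle=t'\cdot\tau+\Oe|t'|\qquad\text{and}\qquad e^{\frac Eh}\langle J\partial_ha,\xi\rangle=t'\cdot\tau+\Oe|t'|\,.$$
Then \eqref{eq.four2} gives $t'\cdot\tau\le(1+\delta_h)\sB_{E,h}(t')$ and $t'\cdot\tau\le(\sigma+\delta_h)\sA_{E,h}(t')$. This completes the proof of \eqref{eq.approx}.
\end{proof}

\subsection{Asymptotic behaviour of the small singular values}\label{se.main}

We can now state and prove the main results. Recall that $f$ is an arbitrary Morse function, and that $\sigma_j$ and $\Sigma_E$ are given by Definition~\ref{de.AB}.

\begin{theorem}\label{th.minmax}
Let $1\le p\le\infty$ and $j\in\{1,\dots,r\}$. As $h\to0$,
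$$s_{j,h}=\sigma_j\,\sqrt{\frac{\beta_p\,h}{2\pi}}\ e^{-\frac{E_j}h}\,\big(1+\epsilon_p(h)\big).$$
If the bar $j$ is simple, then $\sigma_j=|\kappa_j|\,\sw_p(z_j)/\sw_p(x_j)$. If in addition $1<p<\infty$, the factor $1+\epsilon_p(h)$ has a complete asymptotic expansion in powers of $h$.
\end{theorem}

\begin{proof}
The first formula follows from $s_{j,h}=\sqrt h\,\hat s_j$, Proposition~\ref{pr.minmax} and \eqref{eq.ABh}. The value of $\sigma_j$ for a simple bar is given by Remark~\ref{re.simple}. If $1<p<\infty$, the same remark, together with \eqref{eq.Ndiag} and \eqref{eq.diag}, shows that
$$\frac{\sB_{E_j,h}}{\sA_{E_j,h}}=|\kappa_j|\,\frac{\sN_h(\mathbf 1_{z_j})}{\sN_h(\mathbf 1_{x_j})}\,\big(1+O(h^\infty)\big).$$
The expansion then follows from Propositions~\ref{pr.N} and~\ref{pr.minmax}.
\end{proof}

\begin{theorem}\label{th.all}
Let $1<p<\infty$. There is $c_0>0$ such that, for $h$ small enough, every $s\in\mathcal S_{p,h}\cap(0,c_0\sqrt h\,]$ can be written
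$$s=\sigma\,\sqrt{\frac{\beta_p\,h}{2\pi}}\ e^{-\frac Eh}\qquad\text{with}\quad E\in\{E_1,\dots,E_r\}\quad\text{and}\quad\dist(\sigma,\Sigma_E)=o(1).$$
If only one bar $j$ has length $E$, then $s=s_{j,h}\big(1+\Oe\big)$. Both remainders are uniform in $s$.
\end{theorem}

\begin{proof}
Consider a sequence $h\to0$ and a singular value $s\le c_0\sqrt h$ for each of these $h$. Apply Proposition~\ref{pr.all} to $s/\sqrt h$. Along a subsequence, $E$ is constant, $t$ and $\tau$ converge, and $h^{-1/2}s\,e^{E/h}$ converges to some $\hat\sigma>0$. Let $\sA:=\Gamma_{p,k}\sA_E$ and $\sB:=\Gamma_{p,k+1}\sB_E$. By \eqref{eq.ABh} and \eqref{eq.approx}, the limits satisfy
$$\sA(t),\ \sB^*(\tau)\le1\,,\qquad\sB(t),\ \sA^*(\tau)\le\hat\sigma\le t\cdot\tau\,.$$
Since $t\cdot\tau\le\sA(t)\sA^*(\tau)$ and $t\cdot\tau\le\sB(t)\sB^*(\tau)$, all these inequalities are equalities. This means that $\hat\sigma\in\sqrt{\beta_p/2\pi}\ \Sigma_E$. As the sequence was arbitrary, the first assertion follows, uniformly in $s$.

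Assume now that $\cJ_E=\{j\}$. Then $\sB_{E,h}=\varrho\,\sA_{E,h}$ for some number $\varrho$. With $\hat\sigma:=h^{-1/2}s\,e^{E/h}$, the relations \eqref{eq.approx} give
$$\hat\sigma-\delta_h\le\sB_{E,h}(t)\sB_{E,h}^*(\tau)\le\varrho\,(1+\delta_h)^2\qquad\text{and}\qquad\hat\sigma-\delta_h\le\sA_{E,h}(t)\sA_{E,h}^*(\tau)\le\frac{(\hat\sigma+\delta_h)^2}\varrho\,.$$
Hence $\hat\sigma=\varrho\,(1+\Oe)$, and we conclude with Proposition~\ref{pr.minmax}.
\end{proof}

\noindent
Theorems~\ref{th.minmax}' and~\ref{th.all}' follow from these two statements and from Remark~\ref{re.kappa}.

\begin{proof}[Proof of Corollary~\ref{co.cheeger}]
Take $k=0$ and $h=pT$. Writing $\psi=e^{-f/h}u$ in \eqref{eq.poinc}, we see that $\lambda_p(T)=h^{-p}s_{1,h}^p$. We apply Theorem~\ref{th.minmax} with $|\kappa_1|=1$, and we use
$$\Big(\frac{\beta_p}p\Big)^{\frac p2}=(p-1)^{-\frac{p-1}2}\qquad\text{and}\qquad\Big(\frac{\sw_p(z)}{\sw_p(x)}\Big)^p=|\mu|^{\frac p2}\sqrt{\frac{\det\Hess f(x)}{|\det\Hess f(z)|}}\,.$$
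This gives the announced formula.
\end{proof}

\noindent
We end with the weighted $L^p$ norms of cohomology classes. By (F2), a class in $H^\ell(M,\R)$ is represented both by closed forms and by Morse cocycles.

\begin{corollary}\label{co.network}
Let $1\le p\le\infty$ and $0\le\ell\le n$. Uniformly in $\zeta\in H^\ell(M,\R)$,
$$\inf_{\alpha\in\Omega^\ell,\ [\alpha]=\zeta}\big\|e^{-\frac fh}\alpha\big\|_{L^p}=\Gamma_{p,\ell}\ h^{\frac n{2p}-\frac\ell2}\min_{a\in C^\ell,\ [a]=\zeta}\big|e^{-\frac fh}a\big|_p\ \big(1+\epsilon_p(h)\big).$$
\end{corollary}

\begin{proof}
Let $\alpha$ be a closed form representing $\zeta$, and let $\omega:=e^{-F}\alpha$, so that $D\omega=0$. By Proposition~\ref{pr.retract}, $P\omega-I\omega\in\partial_hC^{\ell-1}$. Hence $I\omega+\partial_hC^{\ell-1}$ is the set of the cochains $e^{-F}a$ with $[a]=\zeta$. We claim that
$$\inf_{\omega+D\Omega^{\ell-1}}\|\cdot\|_p=\min_{I\omega+\partial_hC^{\ell-1}}\sN_h\,.$$
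The inequality $\geq$ is \eqref{eq.Nup}. The converse holds because $J(I\omega+\partial_ha')+D\phi=\omega+D(Ja'+\phi-K\omega)$ for all $a'\in C^{\ell-1}$ and $\phi\in\Omega^{\ell-1}$. We conclude with Proposition~\ref{pr.N} and \eqref{eq.scale}.
\end{proof}

\noindent
On a flat torus, for $\ell=1$ and $p<\infty$, the $p$-th power of the left-hand side is the effective energy of a periodic power-law conductor with coefficient $e^{-pf/h}$. The right-hand side describes a network of nonlinear resistors located at the saddle points of $f$. For $p=2$, this network approximation is due to Kozlov \cite{Koz}; see also \cite{BP}.

{\small
\begin{thebibliography}{99}

\bibitem{Amg} S.~Amghibech. Eigenvalues of the discrete $p$-Laplacian for graphs. \emph{Ars Combin.} 67, 2003.

\bibitem{Bar} S.~Barannikov. The framed Morse complex and its invariants. \emph{Adv. Soviet Math.} 21, 1994.

\bibitem{Ber} N.~Berglund. Kramers' law: validity, derivations and generalisations. \emph{Markov Process. Related Fields} 19, 2013.

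\bibitem{BR} P.~Binding and B.~Rynne. Variational and non-variational eigenvalues of the $p$-Laplacian. \emph{J. Differential Equations} 244, 2008.

\bibitem{BZ} J.-M.~Bismut and W.~Zhang. Milnor and Ray--Singer metrics on the equivariant determinant of a flat vector bundle. \emph{Geom. Funct. Anal.} 4, 1994.

\bibitem{Bob} V.~Bobkov. Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist. arXiv:2604.01138, 2026.

\bibitem{BP} L.~Borcea and G.~Papanicolaou. Network approximation for transport properties of high contrast materials. \emph{SIAM J. Appl. Math.} 58, 1998.

\bibitem{BC} A.~Boulanger and G.~Courtois. A Cheeger-like inequality for coexact $1$-forms. arXiv:2103.09167, 2021.

\bibitem{BEGK} A.~Bovier, M.~Eckhoff, V.~Gayrard and M.~Klein. Metastability in reversible diffusion processes~I. Sharp asymptotics for capacities and exit times. \emph{J. Eur. Math. Soc.} 6, 2004.

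\bibitem{BGK} A.~Bovier, V.~Gayrard and M.~Klein. Metastability in reversible diffusion processes~II. Precise asymptotics for small eigenvalues. \emph{J. Eur. Math. Soc.} 7, 2005.

\bibitem{FR} E.~Fadell and P.~Rabinowitz. Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems. \emph{Invent. Math.} 45, 1978.

\bibitem{HKN} B.~Helffer, M.~Klein and F.~Nier. Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach. \emph{Mat. Contemp.} 26, 2004.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. Puits multiples en m\'ecanique semi-classique~IV. \'Etude du complexe de Witten. \emph{Comm. Partial Differential Equations} 10, 1985.

\bibitem{HHS} F.~H\'erau, M.~Hitrik and J.~Sj\"ostrand. Tunnel effect and symmetries for Kramers--Fokker--Planck type operators. \emph{J. Inst. Math. Jussieu} 10, 2011.

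\bibitem{HKS} R.~Holley, S.~Kusuoka and D.~Stroock. Asymptotics of the spectral gap with applications to the theory of simulated annealing. \emph{J. Funct. Anal.} 83, 1989.

\bibitem{Koz} S.~M.~Kozlov. Geometric aspects of averaging. \emph{Russian Math. Surveys} 44, 1989.

\bibitem{Lau} F.~Laudenbach. On the Thom--Smale complex. \emph{Ast\'erisque} 205, 219--233, 1992.

\bibitem{LN} D.~Le~Peutrec and B.~Nectoux. Small eigenvalues of the Witten Laplacian with Dirichlet boundary conditions: the case with critical points on the boundary. \emph{Anal. PDE} 14, 2021.

\bibitem{LNV1} D.~Le~Peutrec, F.~Nier and C.~Viterbo. Precise Arrhenius law for $p$-forms: the Witten Laplacian and Morse--Barannikov complex. \emph{Ann. Henri Poincar\'e} 14, 2013.

\bibitem{LNV2} D.~Le~Peutrec, F.~Nier and C.~Viterbo. Bar codes of persistent cohomology and Arrhenius law for $p$-forms. arXiv:2002.06949, 2020.

\bibitem{Lin} P.~Lindqvist. A nonlinear eigenvalue problem. In \emph{Topics in Mathematical Analysis}. World Scientific, 2008.

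\bibitem{MS} G.~Menz and A.~Schlichting. Poincar\'e and logarithmic Sobolev inequalities by decomposition of the energy landscape. \emph{Ann. Probab.} 42, 2014.

\bibitem{MQY} M.~Miao, X.~Qi and J.~Yin. The first nonzero eigenvalue of the weighted $p$-Laplacian on differential forms. arXiv:2512.07263, 2025.

\bibitem{Mic} L.~Michel. About small eigenvalues of the Witten Laplacian. \emph{Pure Appl. Anal.} 1, 2019.

\bibitem{Muc} B.~Muckenhoupt. Hardy's inequality with weights. \emph{Studia Math.} 44, 1972.

\bibitem{PAO} K.~Perera, R.~P.~Agarwal and D.~O'Regan. \emph{Morse Theoretic Aspects of $p$-Laplacian Type Operators}. Math. Surveys Monogr. 161, Amer. Math. Soc., 2010.

\bibitem{Set} S.~Seto. The first nonzero eigenvalue of the $p$-Laplacian on differential forms. arXiv:1903.05840, 2019.

\bibitem{Sma} S.~Smale. On gradient dynamical systems. \emph{Ann. of Math.} 74, 1961.

\bibitem{UZ} M.~Usher and J.~Zhang. Persistent homology and Floer--Novikov theory. \emph{Geom. Topol.} 20, 2016.

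\bibitem{Vin} G.~H.~Vineyard. Frequency factors and isotope effects in solid state rate processes. \emph{J. Phys. Chem. Solids} 3, 1957.

\bibitem{Wit} E.~Witten. Supersymmetry and Morse theory. \emph{J. Differential Geom.} 17, 1982.

\bibitem{Zha} D.~Zhang. Homological eigenvalues of graph $p$-Laplacians. arXiv:2110.06054, 2021.

\end{thebibliography}
}

\end{document}
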